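\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{cite}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\def \endprf{\hfill {\vrule height6pt width6pt depth0pt}\medskip}
\newenvironment{proof}{\noindent {\bf Proof} }{\endprf\par}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\operatorname{\mathbb{P}}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Lt}[1]{\|#1\|_{L^2}}

\begin{document}

\title{Sharp Bounds for Recovering Low-complexity Models\\ from Random Signs}
\author{Claude}
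\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-0.3in}

\begin{abstract}
This note determines how many non-Gaussian random measurements are needed to recover a structured object by norm minimization. Let $\delta$ be the statistical dimension of the descent cone. We show that $\delta+O(\sqrt\delta)$ random sign measurements suffice, for every norm and in every ambient dimension. The order of the error term is optimal and is the same as for Gaussian measurements. In particular, up to such a term, $2s\log(n/s)+5s/4$ sign measurements recover an $s$-sparse vector in $\R^n$, and $r(6n-5r)$ recover an $n\times n$ matrix of rank $r$. For general subgaussian entries we locate the transition from both sides. It occurs at $(1+o(1))\delta$ when $\delta\gg\log n\log\log n$, and this condition cannot be weakened. For sparse vectors and sign matrices we find the first-order threshold at every sparsity level. The proofs reveal the measurements one at a time and show that each one lowers the statistical dimension by nearly one on average.
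\end{abstract}

{\bf Keywords.} $\ell_1$-norm minimization, nuclear-norm minimization, statistical dimension, universality, random matrices.

\section{Introduction}

Convex programming can reconstruct a structured object from far fewer linear measurements than its ambient dimension. The best known examples are sparse vectors, recovered by minimizing the $\ell_1$ norm \cite{CRT,Donoho}, and low-rank matrices, recovered by minimizing the nuclear norm \cite{RFP}.

It is natural to ask for the precise number of measurements. Cand\`es and Recht \cite{CR} analyzed a least-squares dual multiplier and showed that about $2s\log n$ Gaussian measurements recover an $s$-sparse vector in $\R^n$, and that about $r(3n_1+3n_2-5r)$ recover an $n_1\times n_2$ matrix of rank $r$. They extended the first bound to matrices of random signs, as did Ayaz and Rauhut \cite{AR}. They left open the extension of the second, because the independence that their argument needs is lost outside the Gaussian ensemble.

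The Gaussian case is now settled. Following \cite{Gordon,DT,Stojnic,CRPW}, Amelunxen, Lotz, McCoy and Tropp \cite{ALMT} proved that recovery has a phase transition at $\delta\pm O(\sqrt\delta)$ measurements, where $\delta$ is the statistical dimension of the descent cone. For other distributions there are two kinds of general results. First, $C\delta$ subgaussian measurements suffice for some constant $C$ \cite{MPT}. Second, the transition is universal when $\delta$ is proportional to the ambient dimension $n$. Bayati, Lelarge and Montanari \cite{BLM} proved this for the $\ell_1$ norm, and Oymak and Tropp \cite{OT} placed the transition at $\delta\pm o(n)$ for every convex regularizer; see also \cite{ASH}. An error $o(n)$ gives no information on the leading constant when $\delta\ll n$, which is the case whenever $s\ll n$ or $r\ll\min(n_1,n_2)$.

In this note, we prove that random signs need no more measurements than the Gaussian bound $\delta+O(\sqrt\delta)$, with no condition relating $\delta$ to $n$. To state our results, fix a norm $\|\cdot\|_\cA$ on $\R^n$, a vector $x_0\ne0$ and an $m\times n$ matrix $\Phi$. We say that \emph{recovery is exact} if $x_0$ is the unique minimizer of
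\begin{equation}\label{eq:primal}
\begin{array}{ll}\mbox{minimize}&\|x\|_\cA\\ \mbox{subject to}&\Phi x=\Phi x_0.\end{array}
\end{equation}
The \emph{descent cone} is the closure of the set of $h$ such that $\|x_0+\epsilon h\|_\cA\le\|x_0\|_\cA$ for some $\epsilon>0$. Its \emph{statistical dimension} $\delta$ is the expected squared length of the projection of a standard Gaussian vector onto it. We call $\Phi$ a \emph{sign map} if its entries are independent and uniform on $\{\pm1\}$; the scaling of $\Phi$ plays no role. Our main result is the following.

\begin{theorem}\label{teo:sign}
There is a numerical constant $C$ such that, for every norm, every $x_0$ and every $t\ge1$, a sign map with
\[
m\ge\delta+C\bigl(\sqrt{\delta t}+t\bigr)
\]
gives exact recovery with probability at least $1-e^{-t}$.
\end{theorem}

This is the Gaussian bound of \cite{ALMT} up to the value of $C$, and neither error term can be removed. Our second result covers general entries and includes a converse. We call $\Phi$ a \emph{subgaussian map} with parameter $\kappa$ if its entries are independent, with mean $0$, variance $1$ and $\E\exp(\Phi_{ij}^2/\kappa^2)\le2$. We write $\mu=\max_{ij}|\E\Phi_{ij}^3|$, which vanishes for symmetric entries.

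\begin{theorem}\label{teo:subg}
Let $\Phi$ be a subgaussian map and let $t\ge1$. For a suitable constant $C_\kappa$ depending only on $\kappa$, put
\[
\omega=C_\kappa\Bigl[\sqrt{\delta t}+\mu\sqrt{\delta\log(en/\delta)}+\bigl(t+\log(2+\delta)\bigr)\log(en)\Bigr].
\]
\begin{itemize}
\item If $m\ge\delta+\omega$, recovery is exact with probability at least $1-e^{-t}$.
\item If $m\le\delta-\omega$, then with probability at least $1-e^{-t}$, $x_0$ is not a minimizer of \eqref{eq:primal}.
\end{itemize}
\end{theorem}

For fixed $t$ we always have $\omega=O(\sqrt n)$, in place of the $o(n)$ of \cite{OT}. We have $\omega=o(\delta)$ as soon as $\delta\gg\log n\log\log n$. Section~\ref{sec:discussion} gives a norm with $\delta\asymp\log n\log\log n$ for which $o(\delta)$ sign measurements suffice. Thus the dimension-free converse of Theorem~\ref{teo:sign} is false, and the range of universality just stated is the largest possible.

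For the $\ell_1$ norm we can also treat the remaining small values of $\delta$. Let
\[
I(y)=\tfrac12(1+y)\log(1+y)+\tfrac12(1-y)\log(1-y),\qquad I_s=\E I(y_s),
\]
where $y_s$ is the average of $s$ independent signs.

\begin{theorem}\label{teo:l1}
Let $x_0$ have exactly $s$ nonzero entries, let $\|\cdot\|_\cA$ be the $\ell_1$ norm, and let $\Phi$ be a sign map.
\begin{itemize}
\item If $t\ge1$ and $m\ge2s\log(n/s)+\frac54s+C\bigl(\sqrt{ts\log(en/s)}+t\bigr)$, recovery is exact with probability at least $1-e^{-t}$.
\item Fix $\epsilon\in(0,1)$, let $n\to\infty$ with $1\le s=s(n)\le n$ arbitrary, and put $m_*=\delta/(2sI_s)$. The probability of exact recovery tends to $1$ if $m\ge(1+\epsilon)m_*$, and to $0$ if $m\le(1-\epsilon)m_*$.
\end{itemize}
\end{theorem}

We have $1<2sI_s\le1+2/s$. So signs and Gaussians have the same threshold when $s\to\infty$, and signs are strictly better when $s$ is fixed. For fixed $s$ the threshold is $(\log n)/I_s$ to first order. This constant is not new: Kaibel \cite{Kaibel} found it as the threshold for $s$ vertices of a random $0/1$ polytope to span a face.

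Our last result answers the question left open in \cite{CR}.

\begin{theorem}\label{teo:nuclear}
Let $X_0$ be an $n_1\times n_2$ matrix of rank $r$, let $\|\cdot\|_\cA$ be the nuclear norm, and put $d=r(3n_1+3n_2-5r)$. For $t\ge1$, recovery is exact with probability at least $1-e^{-t}$ if $\Phi$ is a sign map and $m\ge d+C(\sqrt{dt}+t)$. The same holds if $\Phi$ is a subgaussian map and $m\ge d+C_\kappa\bigl(\sqrt{dt}+\sqrt{d\log(ed)}+t\log(ed)\bigr)$.
\end{theorem}

To prove Theorems~\ref{teo:sign} and \ref{teo:subg}, we intersect the descent cone with the hyperplanes orthogonal to the rows of $\Phi$, one at a time, and follow the statistical dimension of what remains. Following a potential through successive rows is in the spirit of the barrier method for eigenvalues \cite{BSS,SV}. Gaussian integration by parts was applied to projections onto cones in \cite{GNP}. Section~\ref{sec:one} analyzes a single row, Section~\ref{sec:bounds} derives the four theorems and a bound for block-sparse signals, and Section~\ref{sec:discussion} discusses sharpness.

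\section{Convex Cones and the Effect of One Measurement}\label{sec:one}

We treat two cases in parallel. In the \emph{sign case}, $\Phi$ is a sign map, we set $L=1$ and $\mu=0$, and $C,c>0$ denote numerical constants. In the \emph{subgaussian case}, we set $L=\log(en)$ and the constants may depend on $\kappa$. Sign maps are covered by both cases. We write $|\cdot|$ for the Euclidean norm and $\ell(x)=\log(en/x)$.

\begin{definition}
Let $K\subset\R^n$ be a closed convex cone, let $P$ be the Euclidean projection onto $K$, and put $F(x)=|Px|^2$. The \emph{statistical dimension} of $K$ is $\delta(K)=\E F(g)$, where $g\sim\mathcal N(0,\Id)$.
\end{definition}

Throughout this section, $D=\delta(K)\ge1$, and $a$ is a row of $\Phi$, independent of $g$.

\subsection{Reduction to One Dimension}

We recall some standard facts. If $K^\circ$ is the polar cone, then
\[
|Px|=\dist(x,K^\circ)=\max\{\ip xh:h\in K,\ |h|\le1\}.
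\]
Moreover $F(x)=\ip x{Px}$, and $F$ is convex with $\nabla F=2P$. For all $x,y$,
\begin{gather}
|Py-Px|^2\le\ip{y-x}{Py-Px},\label{eq:firm}\\
|Py-Px|^2\le F(y)-F(x)-2\ip{y-x}{Px}\le2\ip{y-x}{Py-Px}.\label{eq:breg}
\end{gather}
The Jacobian $J$ of $P$ exists almost everywhere, is symmetric, and obeys $0\preceq J\preceq\Id$. Hence
\begin{equation}\label{eq:J}
\textstyle\sum_jJ_{ij}^2\le J_{ii}\le1.
\end{equation}
The Gaussian Poincar\'e and concentration inequalities give $\operatorname{Var}F(g)\le4D$ and $\P[|Pg|\ge2\sqrt D]\le e^{-D/2}$.

For $v\ge0$, define
\[
z=\ip a{Pg},\qquad R(v)=\ip a{P(g+va)-Pg},\qquad\Gamma(g,a)=F(g)-\inf_{v\ge0}F(g+va).
\]
Given $g$, the variable $z$ is centered and subgaussian with variance $F(g)$. Therefore
\begin{equation}\label{eq:z}
\E z^2=D,\qquad\E z^4\le CD^2,\qquad\P[|z|>vD/32]\le Ce^{-cv^2D}\quad(0<v\le1).
\end{equation}

\begin{lemma}\label{lem:drop}
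The function $R$ is nonnegative and nondecreasing, and
\[
\Gamma(g,a)=2\int_0^\infty(-z-R(v))_+\,dv,\qquad\delta(K)-\delta(K\cap a^\perp)=\E_g[\Gamma(g,a)+\Gamma(g,-a)].
\]
\end{lemma}

\begin{proof}
The convex function $v\mapsto F(g+va)$ has derivative $2(z+R(v))$, and $R(0)=0$. This gives the first claims. The polar of $K\cap a^\perp$ is the closure of $K^\circ+\R a$, so the projection of $g$ onto $K\cap a^\perp$ has squared length $\inf_{u\in\R}F(g+ua)$. By convexity, at most one of $\Gamma(g,a)$ and $\Gamma(g,-a)$ is nonzero, so their sum is $F(g)$ minus this infimum.
\end{proof}

If $R(v)$ were equal to $vD$, the sum $\Gamma(g,a)+\Gamma(g,-a)$ would be $z^2/D$, which has mean one. Our task is therefore to compare $R(v)$ with $vD$.

\subsection{Two Auxiliary Lemmas}

Let $\E_i^a$ and $\E_i^g$ denote integration over $a_i$ alone and over $g_i$ alone, and let $\Delta_i=\Id-\E_i^a$. Below, $\partial_i$ and $\nabla$ are derivatives in $g$.

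\begin{lemma}\label{lem:var}
Let $Y_i,Z_i$ be square-integrable functions of $(g,a)$, with each $Z_i$ Lipschitz in $g$. Then
\begin{align}
\E\Bigl(\sum_i\Delta_iY_i\Bigr)^2&\le\sum_i\E Y_i^2+\sum_{i\ne j}\E(\Delta_jY_i)^2,\label{eq:var1}\\
\E\Bigl(\sum_i(\Id-\E_i^g)\,\partial_iZ_i\Bigr)^2&\le2\sum_i\E|\nabla Z_i|^2,\label{eq:var2}\\
\E\Bigl(\sum_i(g_iZ_i-\partial_iZ_i)\Bigr)^2&\le\sum_i\E Z_i^2+\sum_i\E|\nabla Z_i|^2.\label{eq:var3}
\end{align}
\end{lemma}

\begin{proof}
The $\Delta_i$ are commuting orthogonal projections in $L^2$. For $i\ne j$,
\[
\E[\Delta_iY_i\cdot\Delta_jY_j]=\E[\Delta_i\Delta_jY_i\cdot\Delta_i\Delta_jY_j]\le\tfrac12\E(\Delta_jY_i)^2+\tfrac12\E(\Delta_iY_j)^2,
\]
which gives \eqref{eq:var1}.

For \eqref{eq:var2}, fix $a$ and let $\hat Z_i(\alpha)$ be the coefficients of $Z_i$ in the orthonormal Hermite basis. Write $|\alpha|=\sum_i\alpha_i$. The coefficient of $\partial_iZ_i$ at $\alpha$ is $\sqrt{\alpha_i+1}\,\hat Z_i(\alpha+e_i)$, and $\Id-\E_i^g$ retains the terms with $\alpha_i\ge1$. Since $\sum_{i:\alpha_i\ge1}(\alpha_i+1)\le2|\alpha|$, the Cauchy--Schwarz inequality gives
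\[
\sum_\alpha\Bigl(\sum_{i:\alpha_i\ge1}\sqrt{\alpha_i+1}\,\hat Z_i(\alpha+e_i)\Bigr)^2\le\sum_\alpha2|\alpha|\sum_i\hat Z_i(\alpha+e_i)^2\le2\sum_i\E_g|\nabla Z_i|^2.
\]

Finally, by the second-order Stein identity \cite{Stein,BZ}, the left side of \eqref{eq:var3} equals $\sum_i\E Z_i^2+\sum_{i,j}\E[\partial_jZ_i\,\partial_iZ_j]$.
\end{proof}

Let $a_i^*$ be an independent variable with the \emph{zero-bias} distribution of $a_i$ \cite{GR}. It is characterized by $\E[a_if(a_i)]=\E f'(a_i^*)$ for absolutely continuous $f$. It has mean $\frac12\E a_i^3$, and it is uniform on $[-1,1]$ when $a_i$ is a sign. In the subgaussian case, $\E\exp(a_i^{*2}/2\kappa^2)\le\E[a_i^2\exp(a_i^2/2\kappa^2)]\le C$.

\begin{lemma}\label{lem:compare}
There are constants $C_0\ge1$ and $c_0\in(0,1/4]$ such that
\[
v_0=c_0/\sqrt L\qquad\text{and}\qquad\varepsilon(v)=C_0\bigl(\mu v\sqrt{\ell(D)}+v^2L\bigr)
\]
satisfy $\varepsilon(v_0)\le1/10$ and have the following properties. Let $0<v\le v_0$, let $f:\R\to[0,1]$ be measurable, and put $\bar f=\E f(g_i+va_i)$.
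\begin{enumerate}
\item $\E f(g_i+va_i^*)-\bar f\le\varepsilon(v)(\bar f+D/n)$. In the subgaussian case, the same bound holds for the absolute value of the left side.
\item In the subgaussian case, every positive measure $\theta$ with $\int e^{u^2/2\kappa^2}\theta(du)\le A$ obeys
\[
\int\E f(g_i+vu)\,\theta(du)\le CA(\bar f+n^{-2}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Relative to the standard Gaussian measure $\gamma$, the variable $g_i+vu$ has density $k(x,u)=\exp(vxu-v^2u^2/2)$. Put $p(x)=\E k(x,a_i)$ and $p^*(x)=\E k(x,a_i^*)$. Then $\bar f=\int fp\,d\gamma$, and Jensen's inequality gives $p\ge e^{-v^2/2}\ge1/2$.

In the sign case,
\begin{equation}\label{eq:cosh}
p^*(x)\le\frac{\sinh(vx)}{vx}\le\cosh(vx)=e^{v^2/2}p(x)\le(1+v^2)p(x),
\end{equation}
which proves the first claim.

In the subgaussian case, require $c_0\le1/(4\kappa)$. By Taylor's theorem,
\[
|k(x,u)-1-vxu|\le Cv^2(1+x^2)(1+u^4)e^{v|xu|}.
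\]
Since $v|xu|\le u^2/4\kappa^2+\kappa^2v^2x^2$, it follows that
\[
|p^*(x)-p(x)|\le\mu v|x|+Cv^2(1+x^2)e^{\kappa^2v^2x^2}.
\]
Where $x^2\le4\ell(D)\le4L$, the right side is at most $C(\mu v\sqrt{\ell(D)}+v^2L)p(x)$. Its $\gamma$-integral over the remaining region is at most $C(\mu v+v^2)e^{-\ell(D)}$, and $e^{-\ell(D)}\le D/n$. This proves the first claim and fixes $C_0$. As $\mu\le C$, decreasing $c_0$ ensures $\varepsilon(v_0)\le1/10$.

For the second claim, note that $\int k(x,u)\theta(du)\le Ae^{\kappa^2v^2x^2/2}$. This is at most $CAp(x)$ where $x^2\le8L$, and its $\gamma$-integral over the remaining region is at most $CAe^{-2L}$.
\end{proof}

The pointwise inequality \eqref{eq:cosh} holds however large $x$ is. This is why $n$ does not appear in Theorem~\ref{teo:sign}.

\subsection{The Growth of $R$}

The next proposition is the heart of the argument.

\begin{proposition}\label{prop:slope}
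For $0<v\le v_0$,
\[
\Lt{(R(v)-vD)_+}\le Cv\bigl(\sqrt D+\varepsilon(v)D\bigr).
\]
In the subgaussian case, the same bound holds for $\Lt{R(v)-vD}$, and $\E R(v)\ge vD/2$.
\end{proposition}

\begin{proof}
Fix $v$ and write $R=R(v)$, $\varepsilon=\varepsilon(v)$, $\xi=g+va$ and $w=P\xi-Pg$. Let $\xi^{i,u}$ denote $\xi$ with $a_i$ replaced by $u$, and let $\E^*$ denote integration over $a_i^*$. Define
\[
T_i=\tfrac1v\E_i^a[a_iw_i]=\E^*J_{ii}(\xi^{i,a_i^*}),\qquad\tau_i=\E_i^gT_i,\qquad\nu_i=\E_i^g\E_i^aJ_{ii}(\xi),
\]
and put $\tau=\sum_i\tau_i$ and $\nu=\sum_i\nu_i$. We pass along the chain $R/v\approx\tau\lesssim\nu\approx\ip g{P\xi}\approx F(g)\approx D$.

\smallskip\noindent\emph{Step 1: pointwise bounds and expectations.}
Apply Lemma~\ref{lem:compare} to $J_{ii}(\xi)$ as a function of $\xi_i$, and sum over $i$. We get
\begin{equation}\label{eq:taunu}
\tau-\nu\le\varepsilon(\nu+D),
\end{equation}
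with $|\tau-\nu|$ on the left in the subgaussian case. Next, $\ip g{P\xi}=F(\xi)-v(z+R)$, and \eqref{eq:breg} gives $2vz\le F(\xi)-F(g)\le2v(z+R)$. Hence
\begin{equation}\label{eq:homog}
|\ip g{P\xi}-F(g)-vz|\le vR.
\end{equation}
We have $\E z=0$ and $\E R=v\E\tau$, and Gaussian integration by parts gives $\E\ip g{P\xi}=\E\nu$. So \eqref{eq:homog} implies $|\E\nu-D|\le v^2\E\tau$. Combining this with \eqref{eq:taunu}, $v\le1/4$ and $\varepsilon\le1/10$, we obtain
\begin{equation}\label{eq:means}
\E\tau\le\tfrac43D,\qquad\E\nu\le2D,\qquad\E F(\xi)\le2D.
\end{equation}
In the subgaussian case we also get $\E\tau\ge0.9\E\nu-0.1D\ge D/2$, which is the claim on $\E R$.

We record two consequences of \eqref{eq:firm}:
\begin{equation}\label{eq:energy}
\E|w|^2\le v\E R=v^2\E\tau,\qquad\sum_j\E|\Delta_jP\xi|^2\le v^2\E\tau.
\end{equation}
For the second, let $a_j'$ be an independent copy of $a_j$ and put $\xi'=\xi^{j,a_j'}$. Then
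\[
\E|\Delta_jP\xi|^2=\tfrac12\E|P\xi-P\xi'|^2\le\tfrac v2\E\bigl[(a_j-a_j')(P_j(\xi)-P_j(\xi'))\bigr]=v^2\E\tau_j.
\]

\smallskip\noindent\emph{Step 2: $\Lt{R/v-\tau}\le C\sqrt D$.}
We decompose
\[
R/v-\tau=\sum_i(\Id-\E_i^g)T_i+\frac1v\sum_i\Delta_i(a_iw_i).
\]
We have $T_i=\partial_iZ_i$ with $Z_i=\E^*P_i(\xi^{i,a_i^*})$. By \eqref{eq:J} and Jensen's inequality, $|\nabla Z_i|^2\le T_i$. So \eqref{eq:var2} bounds the second moment of the first sum by $2\E\tau$. By \eqref{eq:var1}, it remains to show that
\begin{equation}\label{eq:weights}
\sum_i\E[a_i^2w_i^2]+\sum_{i\ne j}\E\bigl[a_i^2(\Delta_jP_i(\xi))^2\bigr]\le Cv^2D.
\end{equation}
In the sign case $a_i^2=1$, and this is immediate from \eqref{eq:energy} and \eqref{eq:means}.

In the subgaussian case we remove the weights $a_i^2$ with the second part of Lemma~\ref{lem:compare}. Fix $i\ne j$ and condition on everything except $(g_i,a_i)$. Then $\Delta_jP_i(\xi)$ is a function of $\xi_i$ bounded by $v(1+|a_j|)$. Taking $\theta(du)=u^2\P[a_i\in du]$ gives
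\[
\E\bigl[a_i^2(\Delta_jP_i(\xi))^2\bigr]\le C\E(\Delta_jP_i(\xi))^2+Cv^2n^{-2}.
\]
Next, let $d_i=P_i(\xi)-P_i(\xi^{i,0})=v\int_0^{a_i}J_{ii}(\xi^{i,u})\,du$. Since $w_i-d_i$ does not depend on $a_i$,
\[
\E[a_i^2w_i^2]\le2\E(w_i-d_i)^2+2\E[a_i^2d_i^2]\le4\E w_i^2+4\E[(1+a_i^2)d_i^2].
\]
Since $0\le J_{ii}\le1$, we have $d_i^2\le v|a_i||d_i|$. Taking $\theta(du)=\E[(1+a_i^2)|a_i|\one\{u\text{ lies between }0\text{ and }a_i\}]\,du$ therefore gives
\[
\E[(1+a_i^2)d_i^2]\le Cv^2(\E\nu_i+n^{-2}).
\]
Summing these bounds and using \eqref{eq:energy}, \eqref{eq:means} and $D\ge1$ proves \eqref{eq:weights}.

\smallskip\noindent\emph{Step 3: $\Lt{\ip g{P\xi}-\nu}\le C\sqrt D$.}
Put $Y_i=\E_i^gJ_{ii}(\xi)=\E_i^g[g_iP_i(\xi)]\in[0,1]$. Then
\[
\ip g{P\xi}-\nu=\sum_i\bigl(g_iP_i(\xi)-J_{ii}(\xi)\bigr)+\sum_i(\Id-\E_i^g)J_{ii}(\xi)+\sum_i\Delta_iY_i.
\]
By \eqref{eq:var3}, \eqref{eq:var2} and \eqref{eq:J}, the first two sums have second moments at most $\E F(\xi)+\E\nu$ and $2\E\nu$. For the third, $\E Y_i^2\le\E\nu_i$, and $(\Delta_jY_i)^2\le\E_i^g(\Delta_jP_i(\xi))^2$ by Cauchy--Schwarz. So \eqref{eq:var1} and \eqref{eq:energy} bound its second moment by $\E\nu+v^2\E\tau$. The claim now follows from \eqref{eq:means}.

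\smallskip\noindent\emph{Step 4: conclusion.}
Let $X=R/v-D$. By \eqref{eq:taunu} and \eqref{eq:homog},
\begin{align*}
X&\le|R/v-\tau|+2\varepsilon D+(1+\varepsilon)|\nu-D|,\\
|\nu-D|&\le|\nu-\ip g{P\xi}|+|F(g)-D|+v|z|+v^2D+v^2X_+.
\end{align*}
Take $L^2$ norms and use $v^2\le\varepsilon$ to get $\Lt{X_+}\le C(\sqrt D+\varepsilon D)+\frac12\Lt{X_+}$. The left side is finite because $R\le v|a|^2$, so the first claim follows. In the subgaussian case, the first inequality of the display also holds with $|X|$ on the left, which gives the second claim.
\end{proof}

For the converse we also need an exponential lower tail for $R$. We use the following form of Talagrand's inequality, which follows from \cite[Lemma 1.4]{KZ} and the bound $\|\max_i|a_i|\|_{\psi_2}\le C\sqrt L$. In the subgaussian case, every convex $1$-Lipschitz function $f$ obeys
\begin{equation}\label{eq:talagrand}
\P[|f(a)-\E f(a)|\ge u]\le Ce^{-cu^2/L}\qquad(u\ge0).
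\end{equation}

\begin{lemma}\label{lem:tail}
In the subgaussian case, $\P[R(v)<vD/32]\le Ce^{-cv^2D}$ for $0<v\le v_0$.
\end{lemma}

\begin{proof}
Let $b(g,a)=F(g+va)-F(g)-2vz=2\int_0^vR(u)\,du$. Then $b\le2vR(v)$, so it suffices to bound the probability that $\sqrt b\le v\sqrt D/4$. Proposition~\ref{prop:slope} gives $\E b\ge v^2D/2$. With $w=P(g+va)-Pg$, \eqref{eq:breg} gives $|w|^2\le b$.

Define $\beta(g)\ge0$ by $\beta(g)^2=\E_ab=\E_aF(g+va)-F(g)$. The gradient of $\beta^2$ is $2\E_aw$, which has length at most $2\beta$. Hence $\beta$ is $1$-Lipschitz. As $\E\beta^2\ge v^2D/2$, Gaussian concentration shows that $\beta(g)\ge v\sqrt D/2$ outside an event of probability $Ce^{-cv^2D}$.

Fix such a $g$. The function $b$ is convex in $a$, and its gradient in $a$ is $2vw$. Thus $\sqrt b$ is $v$-Lipschitz in $a$, and $A=\{a:\sqrt b\le v\sqrt D/4\}$ is a closed convex set containing $0$. The function $f=\dist(\cdot,A)$ is convex and $1$-Lipschitz, and $\sqrt b\le v\sqrt D/4+vf$. Taking $L^2$ norms in $a$ and using \eqref{eq:talagrand} gives
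\[
\sqrt D/4\le\Lt{f(a)}\le\E f(a)+C\sqrt L.
\]
Applying \eqref{eq:talagrand} with $u=\E f(a)$ yields $\P[a\in A]\le Ce^{-cD/L}\le Ce^{-cv^2D}$.
\end{proof}

\subsection{One Measurement Removes One Dimension}

For a sufficiently large constant $C_1$, define the decreasing function
\[
\eta(x)=C_1\Bigl(\frac1{\sqrt x}+\mu\sqrt{\frac{\ell(x)}x}+\frac Lx\Bigr),\qquad0<x\le n.
\]
The following proposition is all that we shall use from this section.

\begin{proposition}\label{prop:step}
Let $D=\delta(K)\ge1$ and $G=\delta(K)-\delta(K\cap a^\perp)$.
\begin{enumerate}
\item There is a random variable $0\le W\le G$ with $\E W\ge1-\eta(D)$ and $\E W^2\le C$.
\item In the subgaussian case, $G=G'+G''$ with $G',G''\ge0$ and
\[
\E G'\le1+\eta(D)+CDe^{-cD/L},\qquad\E e^{cG'}\le C,\qquad\E G''\le CDe^{-cD/L}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\Gamma=\Gamma(g,a)$ and $Y=(-z)_+^2/D=2\int_0^\infty(-z-vD)_+\,dv$. Every estimate below applies equally to $-a$, and the two versions of $Y$ add up to $z^2/D$. Direct integration gives
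\begin{equation}\label{eq:integral}
\int_0^\infty e^{-cv^2D}\,v\bigl(\sqrt D+\varepsilon(v)D\bigr)\,dv\le C\Bigl(\frac1{\sqrt D}+\mu\sqrt{\frac{\ell(D)}D}+\frac LD\Bigr).
\end{equation}

By Lemma~\ref{lem:drop},
\[
(Y-\Gamma)_+\le2\int_0^{v_0}\one\{|z|>vD\}\,(R(v)-vD)_+\,dv+\frac{(|z|-v_0D)_+^2}D.
\]
The last term is at most $z^4/(v_0^2D^3)$, whose mean is at most $CL/D$. We bound the mean of the integral by Cauchy--Schwarz, \eqref{eq:z}, Proposition~\ref{prop:slope} and \eqref{eq:integral}. This gives $\E(Y-\Gamma)_+\le\eta(D)/2$. The first claim follows with $W=\min(G,\E_gz^2/D)$.

Now consider the subgaussian case. For $0<v\le v_0$, the event $\mathcal E_v=\{|z|\le vD/32\le R(v)\}$ fails with probability at most $Ce^{-cv^2D}$, by \eqref{eq:z} and Lemma~\ref{lem:tail}. On $\mathcal E_v$, the integrand in Lemma~\ref{lem:drop} vanishes from $v$ onward, so $\Gamma\le2v|z|\le v^2D$. Since $\Gamma\le F(g)$ always holds,
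\[
(\Gamma-Y)_+\le2\int_0^{v_0}\one_{\mathcal E_v^c}\,|R(v)-vD|\,dv+F(g)\one_{\mathcal E_{v_0}^c}.
\]
Arguing as before, and using $\Lt{F(g)}\le3D$, we get $\E G\le1+\eta(D)+CDe^{-cD/L}$.

We have also shown that $\P[\Gamma>u]\le Ce^{-cu}$ for $0<u\le u_0:=v_0^2D$. Put
\[
G'=\E_g\bigl[\min(\Gamma(g,a),u_0)+\min(\Gamma(g,-a),u_0)\bigr],\qquad G''=G-G'.
\]
Jensen's inequality gives $\E e^{cG'}\le C$ for a smaller $c$. Finally, $\E(\Gamma-u_0)_+\le\E[F(g)\one_{\mathcal E_{v_0}^c}]\le CDe^{-cD/L}$, which bounds $\E G''$.
\end{proof}

\section{Bounds}\label{sec:bounds}

Let $K$ be a closed convex cone with $\delta=\delta(K)>0$. Let $K_k$ be its intersection with the kernel of the first $k$ rows of $\Phi$, and put $D_k=\delta(K_k)$ and $G_k=D_k-D_{k+1}\ge0$. Given the first $k$ rows, Proposition~\ref{prop:step} applies to $G_k$ whenever $D_k\ge1$.

Choose $D_*=CL\ge2$ so that $\eta(x)\le1/2$ for $D_*\le x\le n$, and let $\bar\eta=\min(\eta,1/2)$. Since $\ell(x)=\ell(\delta)+\log(\delta/x)$,
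\begin{equation}\label{eq:total}
\int_0^\delta\bar\eta(x)\,dx\le C\bigl(\sqrt\delta+\mu\sqrt{\delta\ell(\delta)}+L\log(2+\delta)\bigr).
\end{equation}
For $t\ge1$ and a sufficiently large constant $C_2$, put
\[
\omega=C_2\bigl[\sqrt{\delta t}+\mu\sqrt{\delta\ell(\delta)}+L(t+\log(2+\delta))\bigr].
\]
In the subgaussian case this is the quantity in Theorem~\ref{teo:subg}. In the sign case it is at most $C(\sqrt{\delta t}+t)$.

\subsection{Success above the Statistical Dimension}

We show that $m\ge\delta+\omega$ implies $K\cap\ker\Phi=\{0\}$ with probability at least $1-e^{-t}$. When $K$ is the descent cone, this event forces exact recovery. Theorem~\ref{teo:sign} and the first part of Theorem~\ref{teo:subg} follow.

Define the potential $\psi(x)=x+2\int_0^x\bar\eta$. It is concave, with $1\le\psi'\le2$. Suppose that $D_k\ge D_*$, and let $W$ be the variable given by Proposition~\ref{prop:step}. By concavity,
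\[
\psi(D_k)-\psi(D_{k+1})\ge\psi'(D_k)G_k\ge(1+2\eta(D_k))W.
\]
Given the first $k$ rows, the right side has mean at least $(1+2\eta(D_k))(1-\eta(D_k))\ge1$ and second moment at most $C$. Since $e^{-x}\le1-x+x^2/2$ for $x\ge0$, every $\lambda>0$ obeys
\[
\E\bigl[e^{\lambda\psi(D_{k+1})}\one\{D_{k+1}\ge D_*\}\bigr]\le e^{-\lambda+C\lambda^2}\E\bigl[e^{\lambda\psi(D_k)}\one\{D_k\ge D_*\}\bigr].
\]
We iterate this bound and optimize over $\lambda$. For any integer $m_1>\psi(\delta)$,
\[
\P[D_{m_1}\ge D_*]\le\exp\Bigl(-\frac{(m_1-\psi(\delta))^2}{4Cm_1}\Bigr).
\]
As $\psi(\delta)\le2\delta$, this is at most $e^{-t}/2$ for $m_1=\lceil\psi(\delta)+C'(\sqrt{\delta t}+t)\rceil$ with $C'$ large.

The remaining cone is small, so a crude bound finishes the proof. We use the subgaussian escape theorem (\cite{MPT}; \cite[Theorem 9.4.7]{Vershynin}), in the following form:
\begin{equation}\label{eq:escape}
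\parbox{0.82\textwidth}{If $K'$ is a closed convex cone and $m_2\ge C\delta(K')$, then the kernel of $m_2$ independent isotropic subgaussian rows meets $K'$ only at $0$ with probability at least $1-2e^{-cm_2}$.}
\end{equation}
Here $C$ and $c$ depend only on the subgaussian constant. Apply \eqref{eq:escape} to $K_{m_1}$ and the next $m_2=\lceil C'(D_*+t)\rceil$ rows. On the event $D_{m_1}<D_*$, it fails with probability at most $e^{-t}/2$. By \eqref{eq:total}, $m_1+m_2\le\delta+\omega$ when $C_2$ is large, which completes the proof.

\subsection{Failure below the Statistical Dimension}

We now work in the subgaussian case, and show that $m\le\delta-\omega$ implies $K\cap\ker\Phi\ne\{0\}$ with probability at least $1-e^{-t}$.

For $k\le m$, put $b_k=\delta-k-\omega/2$. Then $b_k\ge\omega/2\ge D_*$ when $C_2$ is large. Let $N$ be the first $k\le m$ with $D_k<b_k$, and $N=\infty$ if there is none. If $N=\infty$, then $D_m>0$ and $K_m\ne\{0\}$. So it suffices to show that $\P[N\le m]\le e^{-t}$.

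For $k<\min(N,m)$, write $G_k=G_k'+G_k''$ as in Proposition~\ref{prop:step}, and let $\E_k$ be the expectation given the first $k$ rows. For large $C_2$, the following sums over $k<\min(N,m)$ obey
\[
\sum_k\eta(D_k)\le\sum_k\eta(b_k)\le\int_0^\delta\bar\eta\le\frac\omega8,\qquad\sum_kCD_ke^{-cD_k/L}\le C\delta^2e^{-c\omega/2L}\le\frac{e^{-t}}2.
\]
By Markov's inequality, $\sum_kG_k''\le1$ outside an event of probability $e^{-t}/2$.

Consider the martingale $M_j=\sum_{k<\min(j,N)}(G_k'-\E_kG_k')$ for $j\le m$. Its increments are uniformly subexponential, so their conditional moment generating functions are at most $e^{C\lambda^2}$ for $0\le\lambda\le c$. Since $m\le\delta$, the maximal inequality gives
\[
\P\Bigl[\max_{j\le m}M_j\ge\omega/4\Bigr]\le\exp\bigl(-c\min(\omega^2/\delta,\omega)\bigr)\le e^{-t}/2.
\]
Outside these two events, $N\le m$ would imply
\[
N+\frac\omega2<\delta-D_N=\sum_{k<N}G_k\le N+\frac\omega8+\frac\omega4+2.
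\]
This is impossible when $\omega\ge16$, and the claim follows.

It remains to pass from cones to \eqref{eq:primal}. Call $h$ a \emph{strict descent direction} if $\|x_0+\epsilon h\|_\cA<\|x_0\|_\cA$ for some $\epsilon>0$. These directions are closed under positive combinations. They are dense in the descent cone, because subtracting a small multiple of $x_0$ makes any descent direction strict. By monotone convergence, finitely many of them generate a cone $K$ with $\delta(K)\ge\delta-1$. Any nonzero vector in $K\cap\ker\Phi$ shows that $x_0$ is not a minimizer. After enlarging $C_2$, this proves the second part of Theorem~\ref{teo:subg}.

\subsection{Compressed Sensing in the Sign Ensemble}\label{sec:l1}

Let $S$ be the support of $x_0$. After changing the signs of some columns, we may assume that $x_0$ is positive on $S$. The descent cone is $\{h:\sum_{j\in S}h_j+\sum_{j\notin S}|h_j|\le0\}$, so $\delta$ is nondecreasing in $s$. By \cite[Proposition 3.10]{CRPW} and \cite[Proposition 10.2]{ALMT},
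\[
\delta\le2s\log(n/s)+\tfrac54s+1.
\]
The first part of Theorem~\ref{teo:l1} now follows from Theorem~\ref{teo:sign}.

For the second part we need the estimate
\begin{equation}\label{eq:delta-l1}
\delta=(2+o(1))\,s\log n\qquad\text{for }s\le(\log n)^2.
\end{equation}
To see the lower bound, choose $k=s\lceil\log n\rceil$ disjoint groups of $\lfloor(n-s)/k\rfloor$ indices outside $S$. In each group pick the index $j$ that maximizes $|g_j|$, and let $h=-\one_S/s+k^{-1}\sum_j\operatorname{sgn}(g_j)e_j$, the sum running over the chosen indices. Then $h$ lies in the descent cone, $|h|^2=1/s+1/k$, and $\E\ip gh=(1-o(1))\sqrt{2\log n}$. It remains to use $|Pg|\ge\ip gh/|h|$.

The power series of $I$ gives $y^2/2\le I(y)\le y^2/2+y^4/5$, whence $1<2sI_s\le1+2/s$. Thus $m_*\sim\delta$ when $s\to\infty$. In that case, Theorem~\ref{teo:sign} with $t=\log\delta$ gives success. If $s>(\log\log n)^2$, then \eqref{eq:delta-l1} and monotonicity give $\log n\log\delta=o(\delta)$, and Theorem~\ref{teo:subg} gives failure.

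By passing to subsequences, we are left with success for fixed $s$ and failure for $s\le(\log\log n)^2$. In both cases $m_*\sim(\log n)/I_s$. Adding rows can only help, so we may assume $m\sim(1\pm\epsilon)m_*$. The two arguments below adapt ideas from \cite{DFM,Kaibel}. Let $\Phi_S$ be the submatrix of columns in $S$, and let $y\in[-1,1]^m$ be the average of these columns. The $y_i$ are independent copies of $y_s$.

\paragraph{Success for fixed $s$.}
Recovery is exact if $\Phi_S$ is injective and some $q\in\R^m$ and $\lambda>0$ satisfy $(\Phi^*q)_j=\lambda$ on $S$ and $|(\Phi^*q)_j|<\lambda$ off $S$ (\cite{Fuchs}; \cite[Lemma 2.3]{CR}).

Fix $\rho\in(0,1)$, and put $q_i^0=\artanh(\rho y_i)$ and $\alpha=\E[y_1q_1^0]>0$. By symmetry and the law of large numbers, $\Phi_S^*q^0/m\to\alpha\one$ and $\Phi_S^*\Phi_S/m\to\Id$ in probability. Hence, with probability tending to one, $\Phi_S$ is injective and
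\[
q=q^0+\Phi_S(\Phi_S^*\Phi_S)^{-1}(m\alpha\one-\Phi_S^*q^0)
\]
obeys $\Phi_S^*q=m\alpha\one$ and $\|q-q^0\|_\infty=o(1)$. Given $\Phi_S$, each $j\notin S$ satisfies
\[
\P[|(\Phi^*q)_j|\ge m\alpha]\le2e^{-m\alpha}\prod_i\cosh q_i=2\exp\bigl(-m(\alpha-\E\log\cosh q_1^0+o(1))\bigr),
\]
where $o(1)$ tends to zero in probability. Since $I(y)=\sup_q(yq-\log\cosh q)$, the quantity $\alpha-\E\log\cosh q_1^0$ tends to $I_s$ as $\rho\uparrow1$. For $\rho$ close to $1$ the probability above is therefore $o(1/n)$, and a union bound concludes.

\paragraph{Failure for $s\le(\log\log n)^2$.}
We show that $y$ is a convex combination of the columns outside $S$ with probability tending to one. If $\lambda$ is the vector of weights, then $\lambda-\one_S/s$ is a nonzero descent direction in $\ker\Phi$, and recovery is not exact.

By Chebyshev's inequality, $H:=\sum_iI(y_i)\le(1-\epsilon/2)\log n$ with probability tending to one. Fix such a $y$. Let $U$ be the uniform distribution on $\{\pm1\}^m$, and let $Q$ be the product distribution with mean $y$. For $q\in\R^m$, let $E_q=\{x\in\{\pm1\}^m:\ip q{x-y}\ge0\}$.

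Under $Q$, each coordinate is either constant or has variance $\sigma_i^2\ge2/s$, and its fourth central moment is at most $4\sigma_i^2$. So the centered variable $X=\ip q{x-y}$ obeys $\E X^4\le3s(\E X^2)^2$. A centered variable $X\not\equiv0$ is positive with probability at least $(\E X^2)^2/(4\E X^4)$. Hence $Q(E_q)\ge1/(12s)$.

Under $Q$, the variable $\log(dQ/dU)=\sum_i\log(1+y_ix_i)$ has mean $H$ and variance at most $Cm$. It exceeds $H+C'\sqrt{ms}$ with probability at most $1/(24s)$. Since $m\le2s\log n$, for large $n$ and every $q$ we get
\[
U(E_q)\ge\frac1{24s}\exp\bigl(-H-C'\sqrt{ms}\bigr)\ge n^{-1+\epsilon/3}.
\]
By the Sauer--Shelah lemma there are at most $2^{(m+1)^2}$ distinct sets $E_q$. The probability that one of them contains none of the other $n-s$ columns is at most $2^{(m+1)^2}\exp(-(n-s)n^{-1+\epsilon/3})\to0$. Otherwise no hyperplane strictly separates $y$ from these columns, so $y$ is in their convex hull. This completes the proof of Theorem~\ref{teo:l1}.

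\subsection{Block-Sparsity and Low-Rank Matrix Recovery}

For the other two models in \cite{CR}, we only need upper bounds on $\delta$, which we take from the argument of \cite{CRPW}. In both models the norm is decomposable. That is, its subdifferential at $x_0$ is $\{e+y:y\in T^\perp,\ \|y\|_\cA^*\le1\}$ for some subspace $T$ and some $e\in T$.

Let $g_T$ and $g_{T^\perp}$ be the components of $g$, and put $\lambda=\|g_{T^\perp}\|_\cA^*$. The vector $\lambda e+g_{T^\perp}$ lies in the polar of the descent cone, so $|Pg|\le|g_T-\lambda e|$. In both models $\lambda$ is a $1$-Lipschitz function of $g_{T^\perp}$, which is independent of $g_T$. Hence
\begin{equation}\label{eq:decomp}
\delta\le\dim T+|e|^2\E\lambda^2\le\dim T+|e|^2\bigl((\E\lambda)^2+1\bigr).
\end{equation}

Suppose that $x_0$ has $k$ active blocks among $M$ blocks of size $B$, and that $\|\cdot\|_\cA$ is the $\ell_1/\ell_2$ norm. Then $\dim T=kB$, $|e|^2=k$ and $\E\lambda\le\sqrt B+\sqrt{2\log M}$. Theorem~\ref{teo:sign} gives the following.

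\begin{theorem}
In this block-sparse setting, put $d=k(\sqrt B+\sqrt{2\log M})^2+k(B+1)$. For $t\ge1$, a sign map with $m\ge d+C(\sqrt{dt}+t)$ gives exact recovery with probability at least $1-e^{-t}$.
\end{theorem}

For the nuclear norm, $\dim T=r(n_1+n_2-r)$ and $|e|^2=r$. Here $\lambda$ is the spectral norm of an $(n_1-r)\times(n_2-r)$ Gaussian matrix, so $\E\lambda\le\sqrt{n_1-r}+\sqrt{n_2-r}$. Then \eqref{eq:decomp} gives
\[
\delta\le r(n_1+n_2-r)+2r(n_1+n_2-2r)+r=d+r,\qquad d=r(3n_1+3n_2-5r).
\]
Since $d\ge r\max(n_1,n_2)$, we have $r\le\sqrt d$, and the ambient dimension $n_1n_2$ is at most $d^2$. Theorem~\ref{teo:nuclear} now follows from Theorems~\ref{teo:sign} and \ref{teo:subg}.

\section{Discussion}\label{sec:discussion}

Both error terms in Theorem~\ref{teo:sign} are necessary. Take the $\ell_\infty$ norm and $x_0=-\one$. The descent cone is the nonnegative orthant, $\delta=n/2$, and recovery fails whenever the origin is in the convex hull of the columns of $\Phi$. For independent symmetric columns with densities, Wendel's theorem \cite{Wendel} says that this event has probability $\P[\mathrm{Bin}(n-1,\frac12)\ge m]$. The event is closed, so by adding vanishing Gaussian noise we see that its probability for a sign map is at least as large. Hence the term $\sqrt{\delta t}$ is needed. The term $t$ is needed already for the $\ell_1$ norm with $s=1$, because two given columns coincide with probability $2^{-m}$.

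The logarithmic terms in the converse are also necessary, even for sign maps. Take $x_0=\one_S$ with $|S|=s\le(\log n)^2$, and
\[
\|x\|_\cA=\sum_{j\in S}|x_j|+2\sum_{j\notin S}|x_j|.
\]
The descent cone is contained in that of the $\ell_1$ norm. Halving the coordinates outside $S$ of the vector $h$ used for \eqref{eq:delta-l1} then shows that $\delta\asymp s\log n$.

Suppose that some row of $\Phi$ is constant on $S$. Every descent direction $h\in\ker\Phi$ then obeys
\[
2\sum_{j\notin S}|h_j|\le\Bigl|\sum_{j\in S}h_j\Bigr|\le\sum_{j\notin S}|h_j|,
\]
so $h$ is supported on $S$. If $\Phi_S$ is also injective, recovery is exact. By \eqref{eq:escape}, recovery is therefore exact with probability at least $1/2$ when $m\ge C2^s$, and with probability at least $2^{-s}$ when $m\ge Cs$. The choice $s=\lfloor\log_2\log n\rfloor$ gives $\delta\asymp\log n\log\log n$, while $C\log n$ measurements suffice. So the term $\log(2+\delta)\log(en)$ cannot be replaced by one of smaller order in the converse. The choice $s=t=\lceil\log n\rceil$ shows the same for the term $t\log(en)$.

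Several questions remain. We have not made the constants explicit, and we have not shown that the term involving $\mu$ in Theorem~\ref{teo:subg} is necessary. We treat only noiseless measurements. Finally, \cite{OT} allows symmetric entries with only five bounded moments, whereas our proofs use subgaussian tails. For such heavy-tailed entries, the present argument does not improve on their error term.

\begin{small}

\end{small}

\end{document}
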